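\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,dsfont,enumitem}
\usepackage[textwidth=480pt,textheight=650pt,centering]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathbb W}
\newcommand{\1}{\mathds 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\am}{\mathsf a}
\newcommand{\Gm}{\mathsf G}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Bc}{\mathcal B}
\newcommand{\veee}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\wk}{\rightharpoonup}
\newcommand{\un}{\rightrightarrows}
\newcommand{\en}{\mathrm{end}}

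\title{Self-avoiding walk with free boundary conditions:\\ the shifted critical window and the Ginzburg--Landau equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the phase transition of nearest-neighbour strictly self-avoiding walk in a bounded domain of diameter of order $R$, in every dimension $d>4$. The transition occurs at an effective critical point which exceeds $z_c$ by an explicit multiple of $R^{-2}$, to leading order. In a window of width $R^{-d/2}$ about this point, the susceptibility follows the profile of the complete graph, and the two-point function has a plateau shaped by the Dirichlet ground state. This proves, for self-avoiding walk, the conjecture of Liu, Park and Slade on free boundary conditions. Above the window we compute the free energy and the density of the walk. For walks of length of order $R^{d-2}$ they are given by the Ginzburg--Landau (Gross--Pitaevskii) functional, as predicted by the self-consistent field theory of Edwards and de Gennes. The main step is to show that the past of the walk acts on its future as a potential proportional to its density.
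\end{abstract}

\section{Introduction and results}

\subsection{Introduction}

Above the upper critical dimension, the behaviour of a lattice model in a finite volume $V=R^d$ depends strongly on the boundary conditions. For self-avoiding walk on a torus in dimensions $d>4$, the transition is expected to take place in a window of width $V^{-1/2}$ about the critical point $z_c$ of $\Z^d$. Slade \cite{Slad23} and Liu \cite{Liu25} proved that at the lower edge of this window the two-point function has a plateau of height $V^{-1/2}$, for the weakly and the strictly self-avoiding walk respectively. Their tool was a near-critical upper bound for the two-point function on $\Z^d$. See \cite{MS23} for the dilute phase on the torus, and \cite{LS26,DMPS26} for recent work on the near-critical two-point function.

With free boundary conditions, no plateau is expected at $z_c$. Liu, Park and Slade \cite{LPS25} conjectured that the window, with its plateau and its universal profile, reappears about an effective critical point displaced by order $R^{-2}$. This displacement is much larger than the window. The conjecture rests on theorems for the hierarchical $|\varphi|^4$ model \cite{MPS23,PS25}; see also the simulations in \cite{ZGFDG18}. The published results on $\Z^d$ that we know of concern the unshifted critical point, for the Ising model \cite{CJN21} and for percolation \cite{CH20}.

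An older prediction concerns longer walks. In the self-consistent field theory of Edwards \cite{Edwa65} and de Gennes \cite[Chapter~IX]{Genn79}, a confined polymer is a random walk in a potential proportional to its own density, and the square root of the density solves a cubic Schr\"odinger equation. Variational formulas of this type are known for dilute Bose gases \cite{LSY00} and for systems of mutually repelling Brownian motions \cite{ABK06}. For self-avoiding walk, the dense phase has been studied on the complete graph \cite{Slad20} and on a hierarchical lattice \cite{GI95}, and supercritical walks on $\Z^2$ are known to be space-filling \cite{DKY14}. We are not aware of a derivation of the self-consistent equation.

We prove both predictions, for the nearest-neighbour strictly self-avoiding walk, in all dimensions $d>4$ and all bounded Lipschitz domains.

\medskip\noindent
{\bf Notation:} We put $\veee x=\max\{|x|,1\}$ and $\Gamma(x)=\veee x^{2-d}$. The notation $f\lesssim g$ means $f=O(g)$, and $f\ll g$ means $f=o(g)$. Limits are as $R\to\infty$ unless stated otherwise. A walk $\omega=(\omega_0,\dots,\omega_n)$ has $|\omega|=n$ steps and last vertex $\omega_\en$. We use the same letter for its set of vertices.

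\subsection{The model}

Let $d>4$ throughout. Let $c_n(x)$ count the $n$-step self-avoiding walks on $\Z^d$ from $0$ to $x$, and put $c_n=\sum_xc_n(x)$, $G_z(x)=\sum_nc_n(x)z^n$ and $\chi(z)=\sum_nc_nz^n$. Hara and Slade \cite{HS92a,HS92b} proved that there are constants $\am,D>0$ such that
\begin{equation}\label{eq:HS}
c_n\sim\am\,z_c^{-n},\qquad (n^{-1/2}\omega_{\lfloor n\tau\rfloor})_{\tau\le1}\Rightarrow\text{Brownian motion with generator }\tfrac D{2d}\Delta ,
\end{equation}
where $\omega$ is a uniformly random $n$-step self-avoiding walk.

We need one more constant. Let $\nu$ be the law of the two-sided infinite self-avoiding walk $\xi=(\xi_i)_{i\in\Z}$ with $\xi_0=0$, which is constructed in Lemma~\ref{lem:nu}. With $\xi'$ an independent copy, the \emph{excluded volume} is
\begin{equation}\label{eq:kappa}
\kappa=(\nu\otimes\nu)\big(\xi_i\notin\xi'\text{ for all }i\ge1\big).
\end{equation}
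It is strictly positive.

Let $\Omega\subset\R^d$ be a bounded connected Lipschitz domain of volume $1$. Put $\Lambda=R\Omega\cap\Z^d$, $V=R^d$ and $\ip fh=\int_\Omega fh$. Let $H=-\frac D{2d}\Delta$ on $\Omega$ with Dirichlet boundary conditions. Let $\lambda$ be its lowest eigenvalue and $\phi>0$ the eigenfunction with $\ip\phi\phi=1$. We put
\begin{equation}
g=\kappa\int_\Omega\phi^4,\qquad I(s)=\int_0^\infty e^{s\tau-g\tau^2/2}\,d\tau .
\end{equation}
For the unit cube, $\lambda=\pi^2D/2$ and $g=(3/2)^d\kappa$. The two-point function and the susceptibility with free boundary conditions are
\begin{equation}
G^\Lambda_z(x,y)=\sum_{\omega:x\to y}z^{|\omega|},\qquad\chi^\Lambda(z)=\frac1V\sum_{x,y\in\Lambda}G^\Lambda_z(x,y),
\end{equation}
where the first sum is over self-avoiding walks in $\Lambda$.

\subsection{Main results}

The effective critical point $z_R$ is defined in Section~\ref{sec:zR}, as the critical fugacity of a finite-memory walk in $\Lambda$. The first theorem locates it and describes the dilute phase.

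\begin{theorem}\label{thm:dilute}
We have $z_R=z_c(1+(\lambda+o(1))R^{-2})$. If $s<\lambda$ and $V^{-1/2}\ll\eps\ll R^{-2}$, then
\begin{equation}
\chi^\Lambda(z_ce^{s/R^2})\sim\am\ip1{(H-s)^{-1}1}R^2,\qquad\chi^\Lambda(z_Re^{-\eps})\sim\am\ip\phi1^2\,\eps^{-1}.
\end{equation}
\end{theorem}

The second theorem covers the entire window.

\begin{theorem}\label{thm:window}
Let $s\in\R$ and $z=z_R\exp(sV^{-1/2})$. Uniformly in $x,y\in\Lambda$,
\begin{equation}\label{eq:plateau}
G^\Lambda_z(x,y)=G^\Lambda_{z_c}(x,y)+\frac{\am I(s)}{V^{1/2}}\,\phi(x/R)\,\phi(y/R)+o\big(\Gamma(x-y)+V^{-1/2}\big).
\end{equation}
In particular, $\chi^\Lambda(z)\sim\am\ip\phi1^2I(s)V^{1/2}$. If a self-avoiding walk in $\Lambda$ is sampled with weight $z^{|\omega|}$, then $V^{-1/2}|\omega|$ converges in distribution to the law with density $e^{s\tau-g\tau^2/2}/I(s)$ on $(0,\infty)$.
\end{theorem}

After a rescaling of both axes, $I$ is the profile of the complete graph \cite{Slad20}. This is the profile conjectured in \cite{MPS23,MS23,LPS25}. The shape of the domain enters only through $z_R$, $g$ and the factors of $\phi$.

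For the dense phase we use a scale $L=L_R$ and a reference point $z_*$, chosen in one of two ways:
\begin{equation}\label{eq:cases}
\text{Case I: }\ L=R^2,\ z_*=z_c;\qquad\quad\text{Case II: }\ R^2\ll L\le V^{1/2},\ z_*=z_R .
\end{equation}
We allow the fugacity to vary in space. For $s\in C(\bar\Omega)$, let
\begin{equation}
m_s(\omega)=z_*^{|\omega|}\exp\Big(\frac1L\sum_{i=1}^{|\omega|}s(\omega_i/R)\Big),\qquad Z(s)=\sum_\omega m_s(\omega),
\end{equation}
where the sum is over all self-avoiding walks in $\Lambda$. For constant $s$ we have $Z(s)=V\chi^\Lambda(z_*e^{s/L})$. Define
\begin{equation}\label{eq:P}
\Pc(s)=\begin{cases}\displaystyle\max_{\psi\in H^1_0(\Omega)}\int_\Omega\Big(s\psi^2-\frac D{2d}|\nabla\psi|^2-\frac\kappa2\psi^4\Big)&\text{(Case I)}\\[3mm]
\displaystyle\max_{\psi\in\R\phi}\int_\Omega\Big(s\psi^2-\frac\kappa2\psi^4\Big)&\text{(Case II)}.\end{cases}
\end{equation}
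There is a unique non-negative maximiser $\psi_s$. In Case~I it solves the Ginzburg--Landau equation
\begin{equation}\label{eq:GL}
-\tfrac D{2d}\Delta\psi+\kappa\psi^3=s\psi\ \text{ in }\Omega,\qquad\psi=0\ \text{ on }\partial\Omega ,
\end{equation}
and for constant $s$ it is nonzero exactly when $s>\lambda$.

\begin{theorem}\label{thm:dense}
In Case~I, and in Case~II with $L\ll V^{1/2}$, for every $s\in C(\bar\Omega)$,
\begin{equation}\label{eq:dense}
\lim_{R\to\infty}\frac{L^2}V\log\frac{Z(s)}{VL}=\Pc(s).
\end{equation}
If $\omega$ is sampled with weight $m_s(\omega)$, then $\frac LV\sum_i\delta_{\omega_i/R}$ converges weakly to $\psi_s(x)^2dx$, in probability.
\end{theorem}

For example, if $V^{-1/2}\ll\eps\ll R^{-2}$ and $z=z_Re^\eps$, then $\log(\eps\chi^\Lambda(z))\sim\eps^2V/(2g)$ and the walk has $(1+o(1))\eps V/g$ steps. The three theorems together describe the transition for $z-z_c=O(R^{-2})$. There is also a version for walks of fixed length.

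\begin{corollary}\label{cor:fixed}
Let $c_n^\Lambda$ be the number of $n$-step self-avoiding walks in $\Lambda$. If $n/R^{d-2}\to\mathsf m\in(0,\infty)$, then
\begin{equation}\label{eq:fixed}
\lim_{R\to\infty}\frac{\log(z_c^nc_n^\Lambda)}{R^{d-4}}=-\min\Big\{\int_\Omega\Big(\frac D{2d}|\nabla\psi|^2+\frac\kappa2\psi^4\Big):\psi\in H_0^1(\Omega),\ \int_\Omega\psi^2=\mathsf m\Big\}.
\end{equation}
For a uniformly random such walk, $R^{2-d}\sum_i\delta_{\omega_i/R}$ converges in probability to $\psi(x)^2dx$, where $\psi$ is the minimiser.
\end{corollary}

We do not treat $d=4$, or the regime $z-z_c\gg R^{-2}$, or periodic boundary conditions.

\subsection{Organisation}

In Section~\ref{sec:linear} we apply the lace expansion \cite{BS85} to a walk whose memory is slightly shorter than $R^2$, and prove Theorem~\ref{thm:dilute}. Finite-memory walks are a classical device, see \cite{MS93}.

In Section~\ref{sec:obstacle} we prove that a set which locally resembles a self-avoiding walk acts on another walk as a potential, equal to $\kappa$ times its density. This is an analogue of the ``crushed ice'' phenomenon for Brownian motion among small holes \cite{Kac74,RT75,CM82}. The constant $\kappa$ is an analogue of the capacity per step of a random walk range \cite{JO68}.

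Section~\ref{sec:window} derives from this a differential equation for the profile, and proves Theorem~\ref{thm:window}. Section~\ref{sec:dense} proves Theorem~\ref{thm:dense} and Corollary~\ref{cor:fixed} by adding long pieces of walk one at a time. The pieces are joined by the erasure argument that underlies the bubble condition \cite{BFF84}, \cite[Section~1.5]{MS93}.

\section{The effective critical point: proof of Theorem~\ref{thm:dilute}}\label{sec:linear}

\subsection{Preliminaries}

Besides \eqref{eq:HS}, we use three results about $\Z^d$:
\begin{align}
&B(1+B)<1,\quad\text{where }B=\textstyle\sum_{x\ne0}G_{z_c}(x)^2,\label{eq:bubble}\\
&G_{z_c}(x)\sim\mathrm{const}\,|x|^{2-d}\qquad(|x|\to\infty),\label{eq:Hara}\\
&G_z(x)\lesssim\Gamma(x)\exp\big(-c(z_c-z)^{1/2}|x|\big)\qquad(z_c/2\le z\le z_c).\label{eq:Liu}
\end{align}
The first is from \cite[Theorem~2.5]{HS92a} and the second from \cite{Hara08}. The third is Liu's bound \cite{Liu25}, combined with the asymptotics of the mass from \cite{HS92a}. We frequently use $\Gamma*\Gamma(x)\lesssim\veee x^{4-d}$.

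A consequence of \eqref{eq:Liu} is
\begin{equation}\label{eq:tail}
\sup_x\sum_{n\ge r}c_n(x)z_c^n\lesssim r^{1-d/2}.
\end{equation}
To see this, put $z=z_ce^{-1/r}$ and cut a walk into $d$ pieces in all possible ways. By Young's inequality, the terms with $r\le n\le2r$ contribute at most $Cr^{1-d}G_z^{*d}(x)\le Cr^{1-d}\|G_z\|_{d/(d-1)}^d\lesssim r^{1-d/2}$. Now sum over dyadic ranges.

Put
\begin{equation}
T=\lfloor R^{9/5}\rfloor,\qquad\delta=T^{1-d/2}.
\end{equation}
Since $d\ge5$, both $T/R^2$ and $\delta V^{1/2}$ are $O(R^{-1/5})$. Let $K(\omega)$ be the indicator that $\omega_i\ne\omega_j$ whenever $0<j-i\le T$. It is submultiplicative under concatenation. A coincidence $\omega_i=\omega_j$ with $j-i>T$ is called \emph{long}.

Iteration of the lace expansion \cite[Section~5.2]{MS93} gives
\begin{equation}\label{eq:blocks}
K(\omega)=\sum_{\omega=\gamma^1\cdots\gamma^N}\ \prod_{j=1}^NJ(\gamma^j).
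\end{equation}
The sum is over all ways of cutting $\omega$ into \emph{blocks} with at least one step. The signed weight $J$ equals $1$ on single steps, and is otherwise the usual sum over connected graphs with edges of length at most $T$. It is invariant under translation, and $J(\gamma)$ does not depend on $T$ once $T\ge|\gamma|$. All this also applies with $T=\infty$. Sums over blocks have a fixed starting point unless stated otherwise.

\begin{lemma}\label{lem:J}
There is an $\eta>0$ such that $\sum_\gamma|J(\gamma)|\,|\gamma|^{5/4}(z_ce^{\eta/T})^{|\gamma|}\lesssim1$, uniformly in $T\le\infty$.
\end{lemma}

\begin{proof}
We bound $|J|$ by the sum over laces. A lace with $N\ge2$ edges cuts $\gamma$ into $2N-1$ subwalks. Each is self-avoiding and has at most $T$ steps, and all but $N-2$ of them have at least one step. We bound $|\gamma|^{5/4}$ by $(2N)^{1/4}$ times the sum of the corresponding powers for the subwalks. By \cite[Lemma~4.6]{Slad06}, each resulting diagram is at most the supremum norm of the weighted line times the $\ell^2$ norms of the other lines. The supremum norm is bounded by \eqref{eq:tail}, since $5/4<d/2-1$. So these laces contribute $O(N^{5/4}e^{2N\eta}[B(1+B)]^{N/2})$, which is summable for small $\eta$ by \eqref{eq:bubble}. The term $N=1$ is bounded directly by \eqref{eq:tail}.
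\end{proof}

From now on, all fugacities are at most $z_ce^{O(R^{-2})}$. For these, Lemma~\ref{lem:J} and $T\ll R^2$ give
\begin{equation}\label{eq:Jmom}
\sum_{|\gamma|\ge r}|\gamma||J(\gamma)|z^{|\gamma|}\lesssim r^{-1/4},\qquad\sum_\gamma|\gamma|^2|J(\gamma)|z^{|\gamma|}\lesssim T^{3/4}.
\end{equation}

We will insert local functions into \eqref{eq:blocks}. Fix $\ell\ge1$ and consider a segment $\omega[i,i+\ell]$. The blocks containing its steps form a subwalk $\beta$. Either $\beta$ is one block, or it consists of two \emph{end blocks} and a middle walk of fewer than $\ell$ steps. The blocks in the middle walk, those before $\beta$, and those after $\beta$ each resum to a factor $K$. Let $J_{i,\ell}(\beta)$ be the total weight with which $\beta$ arises, when the segment starts at time $i$ of $\beta$. Then
\begin{equation}\label{eq:insert}
K(\omega)\sum_iF(\omega[i,i+\ell])=\sum_{\omega=\omega^-\beta\omega^+}K(\omega^-)\Big(\sum_iJ_{i,\ell}(\beta)F(\beta[i,i+\ell])\Big)K(\omega^+).
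\end{equation}
The end blocks, and the positions in them of the ends of the segment, determine the length of the middle walk. Since $c_jz_c^j$ is bounded, \eqref{eq:Jmom} gives the following for large $R$, with constants independent of $\ell$:
\begin{equation}\label{eq:insbd}
\parbox{0.85\linewidth}{the sum of the absolute values of the terms in $\sum_{\beta,i}J_{i,\ell}(\beta)z^{|\beta|}$ is $O(1)$, and the terms with an end block longer than $r$ contribute $O(r^{-1/4})$.}
\end{equation}

The one-sided version of the next construction is due to Lawler \cite{Lawl89}.

\begin{lemma}\label{lem:nu}
There is a law $\nu$ on two-sided infinite self-avoiding walks, with $\xi_0=0$ and stationary increments, such that for $z=z_ce^{O(R^{-2})}$ and translation-invariant $F$,
\begin{equation}\label{eq:nu}
\lim_{R\to\infty}\sum_{\beta,i}J_{i,\ell}(\beta)F(\beta[i,i+\ell])z^{|\beta|}=\am^{-1}\,\nu\big(F(\xi[0,\ell])\big).
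\end{equation}
In particular $\sum_\gamma|\gamma|J(\gamma)z^{|\gamma|}\to\am^{-1}$. Also $\nu(\xi[0,\ell]=\omega)\le\am z_c^\ell$, so that $\nu(x\in\xi)\lesssim\Gamma(x)$, and $\kappa>0$.
\end{lemma}

\begin{proof}
By \eqref{eq:insbd}, the limit in \eqref{eq:nu} is the same sum with $T=\infty$ and $z=z_c$. By \eqref{eq:insert} with $T=\infty$, this equals
\[
\lim_{z\uparrow z_c}\chi(z)^{-2}\sum_\omega z^{|\omega|}\sum_iF(\omega[i,i+\ell]),
\]
with the sum over self-avoiding walks from $0$. This expression is non-negative for $F\ge0$, and by \eqref{eq:HS} it equals $\am^{-1}$ for $F=1$. It does not change when $F$ is regarded as a function of one more step at either end. So it defines $\nu$. Submultiplicativity gives the bound $\am z_c^\ell$.

Let $X$ be the number of distinct differences $\xi_i-\xi'_j$ with $1\le i,j\le n$. Represent each difference by its largest $i$. Then stationarity gives $n^{-2}\mathbb EX\to\kappa$. Let $Y$ count the quadruples with $\xi_i-\xi'_j=\xi_{i'}-\xi'_{j'}$. Then $\mathbb EY\le n^2\sum_x\nu(x\in\xi)^2\lesssim n^2$. Two applications of the Cauchy--Schwarz inequality give $n^4\le\mathbb EX\,\mathbb EY$, so $\kappa>0$.
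\end{proof}

\subsection{The finite-memory walk in $\Lambda$}\label{sec:zR}

A \emph{site weight} is a function $m:\Z^d\to[0,z_ce^{O(R^{-2})}]$ which vanishes off $\Lambda$. Put $m(\omega)=\prod_{i=1}^{|\omega|}m(\omega_i)$, and define matrices on $\Lambda$ by
\begin{equation}
\Gm[m](x,y)=\sum_{\omega:x\to y}K(\omega)m(\omega),\qquad P[m](x,y)=\sum_{\gamma:x\to y}J(\gamma)m(\gamma).
\end{equation}
We write $\|\cdot\|$ for the operator norm on $\ell^\infty(\Lambda)$. If $\Gm[m]$ is finite, then $\Gm[m]=(\mathrm{Id}-P[m])^{-1}$ by \eqref{eq:blocks}. So, when both Green functions are finite,
\begin{equation}\label{eq:res}
\Gm[m]=\Gm[m']\big(\mathrm{Id}+(P[m]-P[m'])\Gm[m]\big).
\end{equation}
For $m=z\1_\Lambda$ we write $\Gm_z$ and $P_z$. The matrix $\Gm_z$ is symmetric, and $\Gm_z\ge G_z^\Lambda$.

We define $z_R$ to be the radius of convergence of $\sum_{x,y}\Gm_z(x,y)$. If $z_R$ is finite, submultiplicativity implies that this sum diverges as $z\uparrow z_R$.

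For $h:\bar\Omega\to\R$, put $h^R(x)=h(x/R)$. For functions $f_R$ on $\Lambda$, we write $f_R\wk f$ if they are uniformly bounded and $V^{-1}\sum_xf_R(x)h^R(x)\to\ip fh$ for all continuous $h$. We write $f_R\un f$ if $f$ is continuous and $\|f_R-f^R\|_\infty\to0$. A sequence is \emph{precompact} if each subsequence has a further subsequence which converges in this second sense.

\begin{proposition}\label{prop:linear}
We have $z_R=z_c(1+(\lambda+o(1))R^{-2})$. If $f_R\wk f$, $s<\lambda$ and $L\gg R^2$, then
\begin{equation}\label{eq:linear}
R^{-2}\Gm_{z_ce^{s/R^2}}f_R\un\am(H-s)^{-1}f,\qquad L^{-1}\Gm_{z_Re^{-1/L}}f_R\un\am\ip\phi f\phi .
\end{equation}
\end{proposition}

The proof uses two lemmas. Put $\zeta_M=z_ce^{-M/R^2}$ and $\Gamma_M(x)=\Gamma(x)e^{-c\sqrt M|x|/R}$, with $c>0$ small and fixed. A superscript $\ge r$ restricts a sum to walks with at least $r$ steps.

\begin{lemma}\label{lem:bounds}
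\begin{enumerate}[label=(\roman*)]
\item For $z\le z_c$, we have $0\le(\Gm_z-G^\Lambda_z)(x,y)\lesssim\delta\veee{x-y}^{4-d}=o(\Gamma(x-y))$. Hence, for $M\ge1$ and large $R$, $\Gm_{\zeta_M}(x,y)\lesssim\Gamma_M(x-y)$ and $\|\Gm_{\zeta_M}\|\lesssim R^2/M$.
\item Suppose $\|\Gm_z\|\le N$. Then, for $0\le r\le T$,
\begin{equation}\label{eq:ptwise}
\Gm_z^{\ge R^2}(x,y)\lesssim\frac NV,\qquad\Gm_z^{\ge r}(x,y)\lesssim\min\{\Gamma(x-y),r^{1-d/2}\}+\frac NV ,
\end{equation}
and $\|\Gm_z-G_z^\Lambda\|\lesssim N^2(\delta+N/V)$. The bounds \eqref{eq:ptwise} hold for $G_z^\Lambda$ if $\|G_z^\Lambda\|\le N$.
\item For $M\ge0$ and continuous $h$, we have $R^{-2}\Gm_{\zeta_M}h^R\un\am(H+M)^{-1}h$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Cut a walk at the two times of its first coincidence. The loop between them is a polygon with more than $T$ steps, and these have total weight $O(\delta)$ by \eqref{eq:tail}. Iterating, $\Gm_z-G_z^\Lambda\le\sum_{j\ge1}(C\delta)^j(G^\Lambda_z)^{j+1}$. On $\Lambda$ we have $(G_z^\Lambda)^{j+1}(x,y)\le(CR^2)^{j-1}C\veee{x-y}^{4-d}$, and $\delta R^2\to0$. The last two claims follow from \eqref{eq:Liu} and \eqref{eq:HS}.

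(ii) Cut $d$ initial pieces, each of length at most $R^2/d$, from a walk with at least $R^2$ steps. This gives $\Gm_z^{\ge R^2}\lesssim R^{-2d}(\Gm_{z_c})^d\Gm_z$. The entries of $(\Gm_{z_c})^d$ are $O(R^d)$ by (i) and Young's inequality, so the first bound follows. For shorter walks we use $z^n\lesssim z_c^n$, (i) and \eqref{eq:tail}. The same proof applies to $G^\Lambda_z$. To bound $\Gm_z-G_z^\Lambda$, cut at a long coincidence and apply \eqref{eq:ptwise} with $r=T$ to the loop.

(iii) By (i) we may replace $\Gm$ by $G^\Lambda$. By \eqref{eq:tail}, the walks with more than $tR^2$ steps contribute $O(R^2t^{1-d/2})$ to $G^\Lambda_{\zeta_M}h^R$. For the others we apply \eqref{eq:HS}, from any starting points with $x_R/R\to x\in\bar\Omega$. This is legitimate because $\Omega$ is Lipschitz, so that Brownian motion leaves $\Omega$ and $\bar\Omega$ at the same time.
\end{proof}

The second lemma is a regularity estimate. It allows for a set $A=A_R\subset\Lambda$ of obstacles. We put $U_M=\Gamma_M*\1_A$.

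\begin{lemma}\label{lem:reg}
Let $m=z_ce^v\1_{\Lambda\setminus A}$ with $v=O(R^{-2})$, and suppose that $\Gm[m]$ is finite. Let $u=\Gm[m]f$, where $u=O(1)$ and $f=O(R^{-2})$. Then for each $M\ge1$ there is a precompact sequence $u^M$ such that
\begin{equation}\label{eq:reg}
|u-u^M|\le CU_M+\eta_M+o(1)\quad\text{on }\Lambda,
\end{equation}
where $C$ is independent of $M$, and $\eta_M\to0$ as $M\to\infty$. If $A=\varnothing$, then $u$ is precompact.
\end{lemma}

\begin{proof}
Let $m_M=\zeta_M\1_{\Lambda\setminus A}$. By \eqref{eq:res} and \eqref{eq:Jmom}, $u=\Gm[m_M]f_M$ with $\|f_M\|_\infty\lesssim(1+M)R^{-2}$. The case $M=0$ gives $|u|\lesssim R^{-2}\Gm_{z_c}1$. By Lemma~\ref{lem:bounds}(iii), $u$ is therefore uniformly small near $\partial\Omega$.

Let $M\ge1$. Cutting at a visit to $A$ gives
\[
|u-\Gm_{\zeta_M}f_M|(x)\le\sum_{a\in A}\Gm_{\zeta_M}(x,a)\,\|\Gm_{\zeta_M}\|\,\|f_M\|_\infty\lesssim U_M(x).
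\]
Extend $f_M$ by zero to $\Z^d$. By Lemma~\ref{lem:bounds}(i) and (iii),
\[
|\Gm_{\zeta_M}f_M-G_{\zeta_M}*f_M|(x)\lesssim1-M\big((H+M)^{-1}1\big)(x/R)+o(1).
\]
The right-hand side is, up to $o(1)$, the probability that Brownian motion from $x/R$ leaves $\Omega$ before an exponential time of rate $M$. It is small for large $M$ if $\mathrm{dist}(x/R,\partial\Omega)\ge M^{-1/4}$. So \eqref{eq:reg} holds with $u^M=\vartheta^R\cdot(G_{\zeta_M}*f_M)$. Here $\vartheta:\bar\Omega\to[0,1]$ is continuous, vanishes within distance $M^{-1/4}$ of $\partial\Omega$, and equals $1$ beyond twice that distance.

It remains to show that $G_{\zeta_M}*f_M$ is precompact. The identity \eqref{eq:res} on $\Z^d$, with $T=\infty$, gives $G_{\zeta_M}=G_{z_c}*\mu$ with $\|\mu\|_1\lesssim1+MR^{-2}\chi(\zeta_M)\lesssim1$. By \eqref{eq:Hara}, the functions $G_{z_c}*f_M$ are bounded and asymptotically equicontinuous on the scale $R$, uniformly on $\Z^d$. Convolution with $\mu$ preserves these properties.
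\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
For $s\le0$, the first sequence in \eqref{eq:linear} is precompact by Lemma~\ref{lem:reg}. Its limit is identified by Lemma~\ref{lem:bounds}(iii) and the symmetry of $\Gm_z$.

Now let $z=z_ce^{s_R/R^2}\in[z_c,z_R)$ with $s_R\to s<\infty$. Let $N=\|\Gm_z\|\gtrsim R^2$ and $u=N^{-1}\Gm_zf_R$. Along a subsequence, $R^2/N\to b$ and $u\un\bar u$. By \eqref{eq:Jmom} and Lemma~\ref{lem:nu}, $R^2(P_z-P_{z_c})u\wk s\bar u/\am$. So \eqref{eq:res} with $m'=z_c\1_\Lambda$ gives
\begin{equation}\label{eq:limeq}
\bar u=H^{-1}(\am bf+s\bar u).
\end{equation}
Take $f_R=1$. Then $\bar u\ge0$ and $\|\bar u\|_\infty=1$, and pairing with $\phi$ gives $(\lambda-s)\ip\phi{\bar u}=\am b\ip\phi1$. Therefore $s\le\lambda$, with equality exactly when $b=0$. Since $N\to\infty$ as $z\uparrow z_R$, this proves the formula for $z_R$. For $s<\lambda$ we have $b>0$, and \eqref{eq:limeq} gives the first limit in \eqref{eq:linear}.

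If $s=\lambda$, then \eqref{eq:limeq} shows that $\bar u$ is a multiple of $\phi$. Put $\Phi(z)=V^{-1}\sum_{x,y}\Gm_z(x,y)$. Then $\Gm_z1/\Phi(z)\un\phi/\ip\phi1$, uniformly for $z\in[z_Re^{-1/L},z_R)$. Since $\partial_z\Gm_z=\Gm_z(\partial_zP_z)\Gm_z$, Lemma~\ref{lem:nu} gives
\[
z\Phi'(z)=(1+o(1))\frac{\Phi(z)^2}{\am\ip\phi1^2}
\]
uniformly in this interval. We integrate $(1/\Phi)'$ up to $z_R$, where $1/\Phi$ vanishes, and obtain $\Phi(z_Re^{-1/L})\sim\am\ip\phi1^2L$. This is the second limit for $f_R=1$. For general $f_R$, every limit point is a multiple of $\phi$, and the multiple is found by pairing with $1$ and using symmetry.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dilute}]
Combine Proposition~\ref{prop:linear} with Lemma~\ref{lem:bounds}(ii), which gives $\|\Gm_z-G_z^\Lambda\|=o(N)$ when $N\ll V^{1/2}$.
\end{proof}

\section{The past as a potential}\label{sec:obstacle}

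In this section we are in either case of \eqref{eq:cases}, and $z=z_*e^{-1/L}$. For $W\in L^\infty(\Omega)$ and $\tau>0$, define
\begin{equation}
S^W_\tau f=e^{-\tau(H+W)}f\quad\text{(Case I)},\qquad S_\tau^Wf=e^{-\tau\ip W{\phi^2}}\ip\phi f\phi\quad\text{(Case II)}.
\end{equation}
Let $\Gc=\int_0^\infty e^{-\tau}S^0_\tau d\tau$. By Proposition~\ref{prop:linear},
\begin{equation}\label{eq:base}
L^{-1}\Gm_zf_R\un\am\Gc f\qquad\text{whenever }f_R\wk f .
\end{equation}
In particular, \eqref{eq:ptwise} holds with $N=O(L)$.

\subsection{Regular obstacles}

Let $B_p$ be the lattice ball of radius $p$ about $0$.

\begin{definition}
A sequence of sets $A\subset\Lambda$ is \emph{regular with density} $\rho\in L^\infty(\Omega)$ if, for every $p$, every $S\subset B_p$ and every $h\in C(\bar\Omega)$,
\begin{equation}\label{eq:R1}
\frac LV\sum_{a\in A}h^R(a)\1\{(A-a)\cap B_p=S\}\to\nu(\xi\cap B_p=S)\ip h\rho,
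\end{equation}
and if
\begin{equation}\label{eq:R2}
\lim_{p\to\infty}\limsup_{R\to\infty}\frac LV\sum_{a,a'\in A}\Gamma(a-a')\1\{p<|a-a'|<R/p\}=0 .
\end{equation}
A sequence of points $x_R\in\Lambda$ is \emph{free} if $\lim_{M\to\infty}\limsup_{R\to\infty}U_M(x_R)=0$.
\end{definition}

The next proposition is the key to both Theorem~\ref{thm:window} and Theorem~\ref{thm:dense}.

\begin{proposition}\label{prop:key}
Let $A$ be regular with density $\rho$, let $W_R\wk W$, and let $0\le f_R\wk f$. Put $m=z_*e^{-W_R/L}\1_{\Lambda\setminus A}$. For $0\le t_1<t_2<\infty$, let
\[
u(x)=\frac1L\sum_{\omega_0=x,\ t_1L\le|\omega|\le t_2L}K(\omega)m(\omega)f_R(\omega_\en),\qquad\bar u=\am\int_{t_1}^{t_2}S_\tau^{W+\kappa\rho}f\,d\tau .
\]
Then $u\wk\bar u$. Moreover, $u(x_R)\to\bar u(x)$ if $x_R$ is free and $x_R/R\to x$. If $W_R\ge1$, then $t_2=\infty$ is allowed.
\end{proposition}

\begin{proof}
Adding a constant to $W_R$ takes a Laplace transform in $|\omega|/L$. By the continuity theorem, it suffices to treat $W_R\ge1$, $t_1=0$ and $t_2=\infty$. Then $u=L^{-1}\Gm[m]f_R\le L^{-1}\Gm_zf_R$ is bounded. We pass to a subsequence, let $\bar u$ denote the weak limit of $u$, and show that it has the stated value.

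\medskip\noindent\emph{Regularity.}
We may assume that each sequence $u^M$ of Lemma~\ref{lem:reg} converges, for $M=1,2,\dots$. By \eqref{eq:R1}, for continuous $h\ge0$,
\begin{equation}\label{eq:Uweak}
\limsup_{R\to\infty}V^{-1}\sum_xh^R(x)U_M(x)\lesssim M^{-1}\|\rho\|_\infty\|h\|_1 .
\end{equation}
By \eqref{eq:reg}, the limits of the $u^M$ therefore converge uniformly to $\bar u$ as $M\to\infty$. So $\bar u$ is continuous, and with a new sequence $\eta_M\to0$,
\begin{equation}\label{eq:star}
|u-\bar u^R|\le CU_M+\eta_M+o(1)\quad\text{on }\Lambda .
\end{equation}
This gives convergence at free points. With \eqref{eq:Uweak}, it also gives $V^{-1}\sum_x|u-\bar u^R|(x)\to0$.

\medskip\noindent\emph{The equation.}
Let $m_0=z\1_{\Lambda\setminus A}$ and $h\in C(\bar\Omega)$. Put $w_R=L^{-1}\Gm_zh^R$, so that $w_R\un w=\am\Gc h$. By \eqref{eq:res} and the symmetry of $\Gm_z$,
\begin{equation}\label{eq:weak}
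\frac1V\sum_xh^Ru=\frac1V\sum_xw_Rf_R+\frac LV\sum_xw_R\,(P[m]-P[m_0])u-\frac LV\sum_xw_R\,(P_z-P[m_0])u .
\end{equation}
The first term on the right converges to $\ip wf$.

In the second term, \eqref{eq:Jmom} lets us restrict to blocks of bounded length. Such a block avoids $A\cup\Lambda^c$ for all but $o(V)$ starting points, and we may replace $u$ by $\bar u^R$. Also $L(m(\gamma)-m_0(\gamma))=-z^{|\gamma|}\sum_{j\ge1}(W_R(\gamma_j)-1)+o(1)$. By Lemma~\ref{lem:nu}, the second term converges to $-\am^{-1}\ip w{(W-1)\bar u}$.

Let $\Sigma$ be the last sum in \eqref{eq:weak}, including the factor $L/V$. We claim that
\begin{equation}\label{eq:claim}
\Sigma\to\am^{-1}\kappa\ip w{\rho\bar u}.
\end{equation}
Given this, $\bar u=\Gc(\am f-(W-1+\kappa\rho)\bar u)$. Since $W-1+\kappa\rho\ge0$, this equation has in both cases the unique solution $\am\int_0^\infty S_\tau^{W+\kappa\rho}f\,d\tau$.

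\medskip\noindent\emph{Proof of \eqref{eq:claim}.}
The matrix $P_z-P[m_0]$ is a sum over blocks in $\Lambda$ which visit $A$ at a positive time. Let $i$ be the last such time. Fix $\ell$, and use $u=L^{-1}f_R+P[m]u$ to append blocks until time $i+\ell$ is reached. The terms in which $L^{-1}f_R$ is chosen earlier contribute $O_\ell(|A|/V)=o(1)$ to $\Sigma$. What remains is an insertion for the segment $[i-1,i+\ell]$.

Now restrict the end blocks to length at most $r$, where $\ell>4r$. By \eqref{eq:insbd} this costs $O(r^{-1/4})$, uniformly in $\ell$. By \eqref{eq:R1}, only $o(V/L)$ points of $A$ are within a bounded distance of $\Lambda^c$. Therefore
\begin{equation}\label{eq:Sigma}
\Sigma=\frac LV\sum_{a\in A}w^R(a)\sum_{\beta,i:\ \beta_i=a}J_{i-1,\ell+1}(\beta)z_c^{|\beta|}\1\{\beta_j\notin A\ \forall j>i\}\,u(\beta_\en)+O(r^{-1/4})+o(1),
\end{equation}
with the restricted end blocks.

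We make two replacements in \eqref{eq:Sigma}. We impose $\beta_j\notin A$ only for $i<j\le i+\ell$, and we replace $u(\beta_\en)$ by $\bar u^R(a)$. The part of $\beta$ after time $i+\ell$ stays within distance $r$ of $\beta_{i+\ell}$. If it meets $A$, then $U_M(\beta_{i+\ell})\gtrsim r^{2-d}$. By \eqref{eq:star}, the total error is thus at most
\begin{equation}\label{eq:err}
C\eta_M+o(1)+C_r\frac LV\sum_{a,a'\in A}\sum_y\pi_\ell(y)\Gamma_M(a+y-a'),
\end{equation}
where $\pi_\ell$ is the distribution of $\beta_{i+\ell}-\beta_i$ under the absolute weights. It is supported in $B_\ell$ and has mass $O(1)$. The middle walk has at least $\ell-2r$ steps, so $\|\pi_\ell\|_\infty\lesssim\ell^{1-d/2}$ by \eqref{eq:tail}.

We split the sum in \eqref{eq:err} according to $|a-a'|$, using a parameter $p\ge2\ell$. By \eqref{eq:R1}, the upper limit of the part with $|a-a'|\le p$ is at most
\[
C\sum_{y,b}\pi_\ell(y)\,\nu(b\in\xi)\,\Gamma(b-y)\lesssim\sum_y\pi_\ell(y)\veee y^{4-d},
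\]
which is independent of $p$ and tends to $0$ as $\ell\to\infty$. The part with $p<|a-a'|<R/p$ vanishes as $p\to\infty$, by \eqref{eq:R2}. The upper limit of the remaining part is $O(1/M)$, by \eqref{eq:R1} and the boundedness of $\rho$. So \eqref{eq:err} vanishes when $R\to\infty$ and then $\ell,M\to\infty$.

After the replacements, \eqref{eq:nu} shows that the sum over $\beta,i$ equals
\[
\am^{-1}\,\nu(a+\xi_j\notin A\text{ for }1\le j\le\ell)\,\bar u^R(a)+O(r^{-1/4})+o(1).
\]
The probability is a function of $(A-a)\cap B_\ell$. By \eqref{eq:R1}, the main term of \eqref{eq:Sigma} then converges to $\am^{-1}\kappa_\ell\ip w{\rho\bar u}$, where $\kappa_\ell$ is \eqref{eq:kappa} with $i$ restricted to $[1,\ell]$. Let $\ell,M\to\infty$ and then $r\to\infty$.
\end{proof}

\subsection{Typical walks}

We next show that the sets produced by the walk itself are regular. Let $\W_x$ be the measure $L^{-1}K(\omega)z^{|\omega|}$ on walks in $\Lambda$ from $x$. It has bounded mass. On walks with at most $tL$ steps, any weight $L^{-1}K(\omega)m(\omega)$ with $m\le z_*e^{C/L}\1_\Lambda$ is at most $e^{(C+1)t}\W_x$.

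Given an integer $k$, a \emph{cube} is a set $Q=\Z^d\cap\frac Rk(j+[0,1)^d)$, with $j\in\Z^d$, which meets $\Lambda$. We write $Q/R$ for the corresponding cube of side $1/k$ in $\R^d$. A self-avoiding walk $\omega$ in $\Lambda$ is \emph{typical} if the following hold.
\begin{enumerate}[label=(T\arabic*)]
\item $\sum_Q\sum_{S\subset B_k}\big|\#\{a\in\omega\cap Q:(\omega-a)\cap B_k=S\}-\nu(\xi\cap B_k=S)|\omega\cap Q|\big|\le k^{-2d}L$.
\item At most $L/k$ points of $\omega$ are within distance $k$ of the boundary of a cube.
\item $\sum_{a,a'\in\omega,\,|a-a'|>k}\Gamma(a-a')\le k^{-1/2}L$, and $(\Gamma*\1_\omega)(\omega_\en)\le k^{1/2}$.
\item In Case~II, $\sum_Q\big||\omega\cap Q|-|\omega|\int_{\Omega\cap Q/R}\phi^2\big|\le k^{-2d}L$.
\end{enumerate}
We say that $\omega$ is \emph{separated} from a set $A$ if
\begin{equation}
\sum_{y\in\omega}\sum_{a\in A}\Gamma(y-a)\1\{|y-a|\le R/k\}\le k^{-1/2}L .
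\end{equation}

\begin{lemma}\label{lem:typical}
If $k=k_R\to\infty$ slowly enough, then uniformly in $x$ and $A$,
\begin{align}
\W_x(\omega\text{ is not self-avoiding})&\lesssim L\delta+L^2/V,\label{eq:notSA}\\
\W_x(\omega\text{ is self-avoiding but not typical})&=o(1),\label{eq:atyp}\\
\W_x(\omega\text{ is not separated from }A)&\lesssim k^{-3/2}\big((\Gamma*\1_A)(x)+L|A|/V\big).\label{eq:notsep}
\end{align}
\end{lemma}

\begin{proof}
The bound \eqref{eq:notSA} is contained in Lemma~\ref{lem:bounds}(ii). By \eqref{eq:ptwise},
\begin{equation}\label{eq:visit}
\W_x(y\in\omega)\lesssim\Gamma(x-y)+L/V .
\end{equation}
Also $\sum_{y:|y-a|\le R/k}\Gamma(x-y)\Gamma(y-a)\lesssim(R/k)^2\Gamma(x-a)$. Markov's inequality gives \eqref{eq:notsep}.

For \eqref{eq:atyp}, by a diagonal argument it suffices to show that the upper limit is $O(k^{-1/2})$ for fixed $k$. By \eqref{eq:visit}, the count in (T2) has integral $o(L)$. Cutting the walk and using \eqref{eq:ptwise}, the two sums in (T3) have integrals $O(L(k^{4-d}+R^2L/V))$ and $O(1)$. Here $R^2L/V\to0$, so Markov's inequality deals with (T2) and (T3).

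For (T1) and (T4), consider $X=\sum_ih^R(\omega_{i+\ell})F(\omega[i,i+2\ell])$, with $F$ translation invariant and $h$ either the indicator of $Q/R$ or this indicator minus a constant. We expand $X^2$ and apply \eqref{eq:blocks}. Suppose first that the two segments share a block. Then together they are covered by at most $4\ell$ blocks, and by \eqref{eq:Jmom} these terms contribute $O_\ell(LT^{3/4})=o(L^2)$. The other terms factorise as in \eqref{eq:insert}. So
\[
\W_x[X^2]=2L^{-1}(\Gm_z\mathsf M\Gm_z\mathsf M\Gm_z1)(x)+o(L^2),
\]
where $\mathsf M$ is the matrix of one insertion. By \eqref{eq:insbd} and \eqref{eq:nu}, $\|\mathsf M\|\lesssim1$, and $\mathsf Mu_R\wk\am^{-1}\nu(F)hu$ if $u_R\un u$. By \eqref{eq:base}, we conclude that $\W_x[X^2]=o(L^2)$ whenever $\nu(F)\,\Gc(h\,\Gc1)=0$.

In Case~II this holds for $F=1$ and $\ip h{\phi^2}=0$, which gives (T4). In both cases it holds if $\nu(F)=0$. This gives (T1), with the pattern about $\omega_i$ computed from the segment $\omega[i-\ell,i+\ell]$ alone. By \eqref{eq:ptwise}, the number of times $i$ at which the rest of the walk changes the pattern has integral $O(Lk^d(\ell^{1-d/2}+L/V))$. Under $\nu$, the corresponding probability is $O(k^d\ell^{1-d/2})$. Let $\ell\to\infty$.
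\end{proof}

We fix such a sequence $k_R\le\log R$. If $L\ll V^{1/2}$, we also require $k^{3d}L^2/V\to0$.

Given a constant $C_0$, a set $A$ is \emph{admissible} if $|A\cap Q|\le C_0|Q|/L$ for every cube $Q$, and if $A$ can be built from $\varnothing$ in at most $C_0V/L^2$ stages of the following kind. Take a typical walk with at most $C_0L$ steps which is separated from the current set, and add its intersection with some union of cubes.

\begin{lemma}\label{lem:adm}
Every sequence of admissible sets has a regular subsequence. Points $x_R$ are free if
\begin{equation}\label{eq:freept}
\sum_{a\in A}\Gamma(x_R-a)\1\{|x_R-a|\le R/k\}\le1/k .
\end{equation}
\end{lemma}

\begin{proof}
By the bound on $|A\cap Q|$, a subsequence of $\frac LV\sum_{a\in A}\delta_{a/R}$ converges to a measure with bounded density $\rho$. Fix $p$. If $a\in A$ comes from the walk $\omega$, then $(A-a)\cap B_p=(\omega-a)\cap B_p$, unless $a$ is within distance $p$ of the boundary of a cube or of a point added at another stage. By (T2) and separation, there are $o(V/L)$ exceptional points. So (T1) and the uniform continuity of $h$ give \eqref{eq:R1}.

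In \eqref{eq:R2}, the pairs with $R/k<|a-a'|<R/p$ contribute $O(p^{-2})$, by the bound on $|A\cap Q|$. Closer pairs from different stages contribute $o(1)$, by separation. Pairs from one stage contribute $o(1)$ if $|a-a'|>k$, by (T3). If $p<|a-a'|\le k$ they contribute $O(\sum_{|b|>p}\Gamma(b)^2)+o(1)$, by (T1). Finally, \eqref{eq:freept} and the bound on $|A\cap Q|$ give $U_M(x_R)\le1/k+O(1/M)$.
\end{proof}

By passing to subsequences, any bound on the limits in Proposition~\ref{prop:key} therefore holds, up to $o(1)$, uniformly over admissible sets. We use this without further comment.

\section{The critical window: proof of Theorem~\ref{thm:window}}\label{sec:window}

In this section $L=V^{1/2}$, so $L/V=1/L$. We put $\Bc=\Gamma(x-y)+1/L$ and $r=\lfloor\log R\rfloor$. Given $s\in\R$ and $M\ge1+2|s|$, let
\begin{equation}
z=z_Re^{s/L},\qquad z'=z_Re^{-M/L},\qquad\Delta(\gamma)=J(\gamma)(z^{|\gamma|}-z'^{|\gamma|}).
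\end{equation}
Let $A(\omega)=\{\omega_i:i<|\omega|-T\}$. In the next lemma, $O(\cdot)$ is uniform in $M$ for $R\ge R_0(M)$, and $o(\cdot)$ is for fixed $M$.

\begin{lemma}\label{lem:last}
Suppose that $\|G^\Lambda_z\|\lesssim L$. Uniformly in $x,y\in\Lambda$,
\begin{align}
(G_z^\Lambda-G^\Lambda_{z'})(x,y)&=\sum_{\omega,\gamma}z^{|\omega|}\Delta(\gamma)\,\Gm[z'\1_{\Lambda\setminus A(\omega)}](\gamma_\en,y)+O\Big(\frac1{M^2L}\Big)+o(\Bc)\label{eq:last1}\\
&=\sum_{\omega,\gamma}z^{|\omega|}\Delta(\gamma)\,\Gm_{z'}(\gamma_\en,y)+O\Big(\frac1{ML}\Big)+o(\Bc).\label{eq:last2}
\end{align}
The sums are over self-avoiding walks $\omega$ in $\Lambda$ from $x$, and blocks $\gamma$ in $\Lambda$ from $\omega_\en$ with $|\gamma|\le r$.
\end{lemma}

We note that, by \eqref{eq:Jmom} and Lemma~\ref{lem:nu}, and since $\phi$ is continuous and vanishes on $\partial\Omega$,
\begin{equation}\label{eq:junction}
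\sum_{\gamma\subset\Lambda:\ \gamma_0=b,\ |\gamma|\le r}\Delta(\gamma)\phi^R(\gamma_\en)=\frac{M+s}{\am L}\big(\phi^R(b)+o(1)\big)
\end{equation}
uniformly in $b$. Also $\sum_\gamma|\Delta(\gamma)|\lesssim M/L$.

\begin{proof}[Proof of Theorem~\ref{thm:window} assuming Lemma~\ref{lem:last}]
\emph{The length.} Let $x_R/R\to x\in\bar\Omega$. For continuous $f\ge0$, consider the measures
\[
\mu_R^f=L^{-1}\sum_\omega z_R^{|\omega|}f^R(\omega_\en)\,\delta_{|\omega|/L}
\]
on $[0,\infty)$, with the sum over self-avoiding walks in $\Lambda$ from $x_R$. By Proposition~\ref{prop:linear}, $\int e^{s\tau}d\mu_R^f\lesssim1/|s|$ for each $s<0$. Along a subsequence, $\mu_R^f$ and $\mu_R^\phi$ have vague limits $\mu^f$ and $\mu^\phi$, and these integrals converge.

Let $s<0$. We multiply \eqref{eq:last1} by $f^R(y)/L$ and sum over $y$. By \eqref{eq:atyp}, we may restrict to typical $\omega$ with $|\omega|\le tL$, at a cost which vanishes as $R\to\infty$ and then $t\to\infty$. By (T4), such a walk is an admissible set. Along any sequence with $|\omega|/L\to\tau$, it is regular with density $\tau\phi^2$. So is $A(\omega)$, because $T\ll L$. By \eqref{eq:ptwise},
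\[
L^{-1}\sum_\omega z^{|\omega|}(\Gamma*\1_{A(\omega)})(\omega_\en)\lesssim R^2(\delta+1/L),
\]
and this is bounded by a negative power of $R$. So we may also assume that all points within distance $r$ of $\omega_\en$ are free. Proposition~\ref{prop:key} now gives
\[
L^{-1}\big(\Gm[z'\1_{\Lambda\setminus A(\omega)}]f^R\big)(\gamma_\en)=\frac{\am\ip\phi f\phi^R(\gamma_\en)}{M+g|\omega|/L}+o(1).
\]
By Proposition~\ref{prop:linear} and Lemma~\ref{lem:bounds}(ii), $L^{-1}(G_{z'}^\Lambda f^R)(x_R)=\am\ip\phi f\phi(x)/M+O(M^{-3})+o(1)$. With \eqref{eq:junction}, we obtain
\begin{equation}\label{eq:volterra}
\int e^{s\tau}d\mu^f=\frac{\am\ip\phi f\phi(x)}M+\ip\phi f\int e^{s\tau}\frac{M+s}{M+g\tau}\,d\mu^\phi+O(M^{-2}).
\end{equation}
Letting $M\to\infty$ shows that $\mu^f=\ip\phi f\mu^\phi$. Next take $f=\phi$, multiply by $M$, and let $M\to\infty$. This shows that $y(s)=\int e^{s\tau}d\mu^\phi$ obeys
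\begin{equation}
gy'(s)-sy(s)=\am\phi(x)\qquad(s<0).
\end{equation}
One solution is $\am\phi(x)I(s)$. Any other differs from it by a multiple of $e^{s^2/2g}$, and so is unbounded as $s\to-\infty$. Therefore
\begin{equation}\label{eq:vague}
\mu_R^f\to\am\ip\phi f\phi(x)\,e^{-g\tau^2/2}d\tau\quad\text{vaguely}.
\end{equation}

\medskip\noindent\emph{Positive $s$.}
Let $s\in\R$. By \eqref{eq:vague}, we can fix $t$ such that, for large $R$ and every starting point, the walks with $tL\le|\omega|\le(t+1)L$ have total $z$-weight at most $L/4$. Any longer walk can be cut at each of these lengths, of which there are at least $L/2$. So $\|G_z^\Lambda\|\le C_tL+\frac12\|G_z^\Lambda\|$, and hence $\|G_z^\Lambda\|\lesssim L$. This holds also for $s+1$, which controls the tail in \eqref{eq:vague}. Thus
\begin{equation}\label{eq:weakwin}
L^{-1}G_z^\Lambda f^R\un\am I(s)\ip\phi f\phi\qquad(s\in\R).
\end{equation}
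The claims about the susceptibility and the length follow.

\medskip\noindent\emph{The plateau.}
We now use \eqref{eq:last2}. Write $\Gm_{z'}(b,y)=\frac\am{ML}\phi^R(b)\phi^R(y)+E(b,y)$. Since \eqref{eq:linear} holds for every weakly convergent sequence $f_R$, symmetry gives $\sum_b|E(b,y)|=o(L)$ uniformly in $y$. By \eqref{eq:ptwise}, $|E(b,y)|\lesssim\Gamma(b-y)+1/L$ and $G_z^\Lambda(x,b)\lesssim\Gamma(x-b)+1/L$. So $E$ contributes to \eqref{eq:last2} at most
\[
\frac{CM}L\Big(o(1)+r^{d-4}\veee{x-y}^{4-d}+R^2/L\Big)=o(\Bc).
\]
By \eqref{eq:junction} and \eqref{eq:weakwin}, the other term contributes $(1+s/M)\am I(s)\phi^R(x)\phi^R(y)/L+o(1/L)$. Finally, by submultiplicativity and \eqref{eq:ptwise},
\[
0\le(G_{z'}^\Lambda-G_{z_c}^\Lambda)(x,y)\le(1-z_c/z')(G_{z_c}^\Lambda G_{z'}^\Lambda)(x,y)\lesssim R^{-2}\veee{x-y}^{4-d}+\frac1{ML}.
\]
The first term on the right is $o(\Bc)$: for any $\eps>0$, it is $O(\eps^2\Gamma(x-y))$ if $|x-y|\le\eps R$, and otherwise it is $O_\eps(R^{2-d})=o(1/L)$. Letting $M\to\infty$ proves \eqref{eq:plateau}.
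\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:last}]
Telescoping the product over blocks in \eqref{eq:blocks} gives, for every walk $\sigma$,
\[
K(\sigma)(z^{|\sigma|}-z'^{|\sigma|})=\sum_{\sigma=\omega\gamma\omega'}K(\omega)z^{|\omega|}\,\Delta(\gamma)\,K(\omega')z'^{|\omega'|}.
\]
We multiply by the indicator that $\sigma$ has no long coincidence, and sum over walks $\sigma$ in $\Lambda$ from $x$ to $y$. The left-hand side becomes $(G_z^\Lambda-G_{z'}^\Lambda)(x,y)$. On the right-hand side, $\omega$ is forced to be self-avoiding.

By \eqref{eq:ptwise}, $G_z^\Lambda\lesssim\Gamma+1/L$ and $\Gm_{z'}\lesssim\Gamma+1/(ML)$. For these two majorants, and hence for the kernels themselves,
\begin{equation}\label{eq:conv}
\sum_aG_z^\Lambda(x,a)\Gm_{z'}(a+e,y)\lesssim\veee{x-y+e}^{4-d}+M^{-1}+R^2/L .
\end{equation}
This is $O(1)$ for all $e$, so by \eqref{eq:Jmom} the blocks with $|\gamma|>r$ contribute $O(Mr^{-1/4}/L)=o(\Bc)$. If $|e|\le r$, then \eqref{eq:conv} is $O(M^{-1})+o(L\Bc)$.

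The sum in \eqref{eq:last1} forbids visits of $\omega'$ to $A(\omega)$, and all such visits are long coincidences. It ignores three other kinds of long coincidence. In each case we cut the walk at the repeated vertex $a$.

(a) \emph{Both times belong to $\omega'$.} The loop has weight $O(\delta+1/(ML))$. Also $\Gm_{z'}^2\lesssim(L/M)(\Gamma+1/(ML))$. So the weight of $\omega'$ is at most $(CM^{-2}+o(1))(\Gamma+1/(ML))$. By \eqref{eq:conv}, the error is $O(M^{-2}L^{-1})+o(\Bc)$.

(b) \emph{One time belongs to $\gamma$.} Then $\omega$ or $\omega'$ contains a walk of at least $T/2$ steps which joins $a$ to a point within distance $r$ of $a$. Together with $\gamma$, it has weight $O((M/L)r^{2d}(\delta+1/L))=o(1/L)$. By \eqref{eq:conv}, the error is $o(\Bc)$.

(c) \emph{The walk $\omega'$ meets the last $T$ steps of $\omega$.} The loop at $a$ consists of a part of $\omega$ with at most $T$ steps, then $\gamma$, then a part of $\omega'$. One of the two parts has at least $T/3$ steps. The first part has total weight $O(T)$. By \eqref{eq:ptwise}, the loop has weight at most
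\[
\frac{CM}L\big(T(\delta+1/L)+\delta R^2\big)=o(1/L),
\]
and again the error is $o(\Bc)$. This proves \eqref{eq:last1}.

For \eqref{eq:last2}, we must also allow $\omega'$ to visit $A(\omega)$. The resulting loop has weight at most $C(\delta+1/L)\cdot(M/L)\cdot(L/M)\lesssim1/L$. By \eqref{eq:conv}, the error is $O(M^{-1}L^{-1})+o(\Bc)$.
\end{proof}

\section{The dense phase: proof of Theorem~\ref{thm:dense}}\label{sec:dense}

\subsection{Preliminaries}

In this section $L\ll V^{1/2}$. By \eqref{eq:notSA} and \eqref{eq:atyp}, walks which are not typical have $\W_x$-measure $o(1)$.

We recall some standard facts about \eqref{eq:P}. As a function of $\psi^2$, the functional is concave, and its quartic term makes it strongly concave in $L^2$. So $\psi_s$ is unique, $s\mapsto\psi_s^2$ is continuous in $L^2$, and $\Pc$ is differentiable with derivative $\psi_s^2$. The function $\psi_s$ is continuous on $\bar\Omega$, and it is either zero or positive in $\Omega$. By the Euler--Lagrange equation, or by the second variation if $\psi_s=0$,
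\begin{equation}\label{eq:EL}
\Pc(s)=\frac\kappa2\int_\Omega\psi_s^4,\qquad\big\|S_\tau^{\kappa\psi_s^2-s}\big\|_{L^2\to L^2}\le1,\qquad S_\tau^{\kappa\psi_s^2-s}\psi_s=\psi_s .
\end{equation}

\begin{proposition}\label{prop:bounds}
For $s\in C(\bar\Omega)$ and $\eta>0$,
\[
\Pc(s-\eta)-o(1)\le\frac{L^2}V\log\frac{Z(s)}{VL}\le\Pc(s+\eta)+o(1).
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:dense} assuming Proposition~\ref{prop:bounds}]
Letting $\eta\to0$ gives \eqref{eq:dense}. For continuous $h$, the expectation of $\exp(\eps L^{-1}\sum_{i\ge1}h^R(\omega_i))$ equals $Z(s+\eps h)/Z(s)$. Since $V/L^2\to\infty$ and $\Pc$ is differentiable, the exponential Markov inequality with small $\eps$ of either sign gives $\frac LV\sum_ih^R(\omega_i)\to\ip h{\psi_s^2}$ in probability.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fixed}]
We use Case~I with constant $s$. The mass $\mathsf m(s)=\int\psi_s^2=\Pc'(s)$ is continuous and non-decreasing. It vanishes at $s=\lambda$, and it is unbounded because $\Pc(s)\ge(s-\lambda)^2/(2g)$ for $s\ge\lambda$. Let $s$ be the largest solution of $\mathsf m(s)=\mathsf m$. Then $\psi_s$ is the minimiser in \eqref{eq:fixed}, and the right-hand side of \eqref{eq:fixed} equals $\Pc(s)-s\mathsf m$. The upper bound follows from $z_c^nc_n^\Lambda\le e^{-sn/R^2}Z(s)$.

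For the lower bound let $s'>s$. By Theorem~\ref{thm:dense}, there is an $n'\sim\mathsf m(s')R^{d-2}$ with
\[
R^{4-d}\log(z_c^{n'}c_{n'}^\Lambda)\ge\Pc(s')-s'\mathsf m(s')-o(1).
\]
Since $n'>n$, we have $z_c^{n'}c_{n'}^\Lambda\le z_c^nc_n^\Lambda\cdot z_c^{n'-n}c_{n'-n}\lesssim z_c^nc_n^\Lambda$. Let $s'\downarrow s$.

Under the uniform measure, the expectation of $\exp(\eps R^{-2}\sum_{i\ge1}h^R(\omega_i))$ is at most $e^{-sn/R^2}Z(s+\eps h)/(z_c^nc_n^\Lambda)$. The density profile follows as in the previous proof.
\end{proof}

\subsection{Upper bound}

We follow the walk and record part of its past as an obstacle, until the density of the obstacle reaches the Ginzburg--Landau profile.

\begin{proof}[Proof of upper bound of Proposition~\ref{prop:bounds}]
Let $\psi=\psi_{s+\eta}$, and let $v_Q$ be the supremum of $\kappa\psi^2$ on $\Omega\cap Q/R$. For $A\subset\Lambda$ and $x\in Q$, put
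\[
\rho_Q(A)=\frac{L|A\cap Q|}{|Q|},\qquad w_A(x)=(v_Q-\kappa\rho_Q(A))_+,\qquad\Phi(A)=\frac1{2\kappa L^2}\sum_Q|Q|\,(v_Q-\kappa\rho_Q(A))_+^2 .
\]
By \eqref{eq:EL}, $\Phi(\varnothing)=(\Pc(s+\eta)+o(1))V/L^2$.

Fix a large $t$. Let $\omega$ be a self-avoiding walk, disjoint from $A$, with $tL\le|\omega|\le2tL$. Call it \emph{good} if it is typical and separated from $A$. If $\omega$ is good and has at least $L$ points in $\{w_A>0\}$, let $A[\omega]$ be the union of $A$ with these points. Otherwise let $A[\omega]=A$.

Let $\mathcal A$ be the family of sets obtained from $\varnothing$ by repeating this operation. One operation raises $\rho_Q$ by at most $CtL^2k^d/V=o(1)$, so $\kappa\rho_Q\le v_Q+o(1)$ on $\mathcal A$. Hence $|A|\lesssim V/L$, and at most $O(V/L^2)$ operations change the set. The sets in $\mathcal A$ are therefore admissible.

For good $\omega$,
\begin{equation}\label{eq:bellman}
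\frac1L\sum_{i\ge1}w_A(\omega_i)+\Phi(A[\omega])-\Phi(A)\le C,
\end{equation}
with $C$ independent of $t$. Indeed, if fewer than $L$ points lie in $\{w_A>0\}$, the left-hand side is at most $\|\kappa\psi^2\|_\infty$. Otherwise, by Taylor's theorem, it is at most $\frac\kappa2\sum_Q|\omega\cap Q|^2/|Q|=o(1)$.

Let $\tilde m=z_*e^{(s^R-w_A)/L}\1_{\Lambda\setminus A}$. Along a regular subsequence with density $\rho$, suppose that $w_A\wk\bar w$. Since $w_A+\kappa\rho_Q\ge v_Q$, we have $\bar w+\kappa\rho-s\ge\kappa\psi^2-(s+\eta)+\eta$. By Proposition~\ref{prop:key} and \eqref{eq:EL}, uniformly in $A\in\mathcal A$,
\begin{equation}\label{eq:piece}
\frac1{tLV}\sum_{\omega:\ tL\le|\omega|\le2tL}K(\omega)\tilde m(\omega)\le\am e^{-\eta t}+o(1),
\end{equation}
where the starting point is summed over $\Lambda$. We have $V^{-1}\sum_{x\in\Lambda}(\Gamma*\1_A)(x)\lesssim R^2|A|/V\lesssim1$. So by Lemma~\ref{lem:typical}, the walks which are not good contribute $o(1)$ to a sum like \eqref{eq:piece}, even with the weight $m_s$. With \eqref{eq:bellman}, this gives
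\begin{equation}\label{eq:step}
\frac1{tLV}\sum_\omega m_s(\omega)\,e^{\Phi(A[\omega])-\Phi(A)}\le Ce^{-\eta t}+o(1),
\end{equation}
where the sum is over self-avoiding walks in $\Lambda\setminus A$ with $tL\le|\omega|\le2tL$.

Let $Y$ be the maximum over $A\in\mathcal A$ and $x\in\Lambda$ of $e^{-\Phi(A)}\sum_\sigma m_s(\sigma)$. Here $\sigma$ runs over self-avoiding walks in $\Lambda$ from $x$ which avoid $A$ at all positive times. Since $\Phi\ge0$, the walks with $|\sigma|\le(2t+2)L$ contribute at most $C_tL$. We cut a longer walk as $\sigma=\omega^0\omega\sigma'$, and average over the choices of $|\omega^0|\in[L,2L]$ and $|\omega|\in[tL,2tL]$. By the first bound of \eqref{eq:ptwise}, the averaged weight of $\omega^0$ is $O(1/V)$ for each position of its endpoint. The walk $\sigma'$ avoids $A[\omega]$ at positive times. So \eqref{eq:step} gives
\[
Y\le C_tL+(Ce^{-\eta t}+o(1))Y .
\]
As $Y$ is finite, $Y\le2C_tL$ for large $t$ and $R$. Finally, $Z(s)\le|\Lambda|Ye^{\Phi(\varnothing)}$.
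\end{proof}

\subsection{Lower bound}

We build the walk from long pieces. The following estimate shows that each piece costs only a constant, independently of its length and of $\|\rho\|_\infty$.

\begin{lemma}\label{lem:jensen}
Let $s\in C(\bar\Omega)$ with $\psi=\psi_s\ne0$, let $\mathsf B\subset\Omega$ be a closed ball, and let $C_1<\infty$. There are $c,t_0>0$ with the following property. Let $x\in\mathsf B$, let $0\le f\le1$ with $\int_{\mathsf B}f\ge|\mathsf B|/2$, and let $W\in L^\infty(\Omega)$ satisfy $\ip W{\psi^2}=0$. In Case~I, assume also that $\int(1+|x-y|^{2-d})|W(y)|\,dy\le C_1$. Then
\[
\big(S_\tau^{\kappa\psi^2-s+W}f\big)(x)\ge c\qquad(\tau\ge t_0).
\]
\end{lemma}

\begin{proof}
In Case~II the left-hand side equals $\ip\phi f\phi(x)$. In Case~I, let $q_\sigma$ be the kernel of $S_\sigma^{\kappa\psi^2-s}$, and let $\hat\psi=\psi/\|\psi\|_2$ be its ground state. By the spectral gap, $q_\sigma(x,y)=\hat\psi(x)\hat\psi(y)+O(e^{-c\sigma})$ uniformly for $\sigma\ge1$. Also $\int_0^1q_\sigma(x,y)\,d\sigma\lesssim|x-y|^{2-d}$. So $h_\sigma=S_\sigma^{\kappa\psi^2-s}f$ equals $\ip{\hat\psi}f\hat\psi+O(e^{-c\sigma})$, and $h_\tau(x)\gtrsim1$ for large $\tau$. By the Feynman--Kac formula and Jensen's inequality,
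\[
\big(S_\tau^{\kappa\psi^2-s+W}f\big)(x)\ge h_\tau(x)\exp\Big(-\frac1{h_\tau(x)}\int_0^\tau\!\!\int_\Omega q_\sigma(x,y)W(y)h_{\tau-\sigma}(y)\,dy\,d\sigma\Big).
\]
The integral over $\sigma\le1$ is $O(C_1)$. For $\sigma\ge1$, the leading term vanishes since $\ip W{\psi^2}=0$, and the rest is $O(C_1(e^{-c\sigma}+e^{-c(\tau-\sigma)}))$. So the double integral is bounded uniformly in $\tau$.
\end{proof}

\begin{proof}[Proof of lower bound of Proposition~\ref{prop:bounds}]
Let $\psi=\psi_{s-\eta}$. If $\psi=0$, we only need $Z(s)\gtrsim VL$. This follows from Proposition~\ref{prop:key} with $A=\varnothing$ and \eqref{eq:notSA}. So assume $\psi\ne0$, and put $X_*=\int\psi^4$ and $Y_*=\Pc(s-\eta)/\eta$. Below, $c$ and $C$ are independent of the large parameter $t$.

\medskip\noindent\emph{A random sequence of pieces.}
Fix a closed ball $\mathsf B\subset\Omega$. For a set $A$ with $|A|\le(Y_*+1)V/L$, let $\mathcal T(A)$ be the set of lattice points $x\in R\mathsf B$ which satisfy \eqref{eq:freept} and $(\Gamma*\1_A)(x)\le C_2$. By Markov's inequality, \eqref{eq:freept} fails at only $O(V/k)$ points. Likewise, we can fix $C_2$ so that $\mathcal T(A)$ always contains two thirds of the lattice points of $R\mathsf B$.

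Starting at a lattice point $x_0\in R\mathsf B$, we choose walks $\omega^1,\omega^2,\dots$ successively. Let $x_j$ be the endpoint of $\omega^j$, let $A_j=\omega^1\cup\dots\cup\omega^j$ with $A_0=A_{-1}=\varnothing$, and put
\[
X_j=\frac LV\sum_{l\le j}\sum_{i\ge1}\psi^R(\omega^l_i)^2,\qquad Y_j=\frac LV\sum_{l\le j}|\omega^l|,\qquad\theta_j=X_j/X_* .
\]
The walk $\omega^{j+1}$ is chosen among the walks from $x_j$ which
\begin{enumerate}[label=(\alph*)]
\item have between $tL$ and $2tL$ steps, avoid $A_{j-1}$, and end in $\mathcal T(A_j)$;
\item are typical and separated from $A_j$.
\end{enumerate}
It is chosen with probability proportional to $m_{s_j}(\omega)$, where $s_j=s-\eta-(1-\theta_j)\kappa\psi^2$. Let $Z_j$ be the normalising constant. We stop with \emph{failure} as soon as $|A_j\cap Q|>C_3|Q|/L$ for some cube, where $C_3$ will be chosen depending on $t$. Otherwise we stop with \emph{success} as soon as $X_j\ge X_*$ or $Y_j\ge Y_*$. The number $N$ of pieces is at most $N_*=Y_*V/(tL^2)+1$. Let $\mathbb Q$ be the law of the sequence.

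\medskip\noindent\emph{The normalising constants.}
We claim that there is a $c>0$, independent of $t$ and $C_3$, such that before stopping
\begin{equation}\label{eq:Zj}
Z_j\ge ctL\qquad(t\ge t_0,\ R\ge R_0(t,C_3)).
\end{equation}
Since $x_j\in\mathcal T(A_{j-1})$, (T3) gives $(\Gamma*\1_{A_j})(x_j)\le C_2+k^{1/2}$. So by Lemma~\ref{lem:typical}, we may replace condition (b) by the factor $K(\omega)$, at a cost $o(L)$.

The set $A_{j-1}$ is admissible and $x_j$ is free for it. Consider a regular subsequence, with density $\rho$, along which $\theta_j\to\theta$, $x_j/R\to x$ and $\1_{\mathcal T(A_j)}\wk f$. Then $\ip\rho{\psi^2}=\theta X_*$, because separation implies that only $o(V/L)$ points are counted more than once in $X_j$. Thus $W=\kappa(\rho-\theta\psi^2)$ satisfies $\ip W{\psi^2}=0$. We have $\int\rho\le Y_*$, and in Case~I also $\int|x-y|^{2-d}\rho(y)\,dy\le C_2$. The potential in Proposition~\ref{prop:key} is $\kappa\psi^2-(s-\eta)+W$. So Lemma~\ref{lem:jensen}, applied with $s-\eta$, proves \eqref{eq:Zj}.

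\medskip\noindent\emph{Failure is unlikely.}
Let $\mathcal F_j$ be generated by the first $j$ pieces. By \eqref{eq:Zj}, \eqref{eq:visit} and \eqref{eq:ptwise},
\[
\mathbb Q(y\in\omega^{j+1}\mid\mathcal F_j)\le C_t\big(\Gamma(x_j-y)+L/V\big),\qquad\mathbb Q(x_{j+1}=y\mid\mathcal F_j)\le C_t/V,
\]
with $C_t$ independent of $C_3$. Hence $\mathbb E[|\omega^{j+1}\cap Q|\mid\mathcal F_{j-1}]\le C_tL|Q|/V$ for $j\ge1$. So $|A_j\cap Q|$ is at most $C_t'|Q|/L$ plus two martingales, each with at most $N_*$ increments of size $O(tL)$. Take $C_3=C_t'+2$. By Doob's inequality and a union bound over cubes, failure has probability $O_t(k^{3d}L^2/V)=o(1)$.

\medskip\noindent\emph{The weight of a successful sequence.}
By the definition of $s_j$,
\[
m_s(\omega^{j+1})=m_{s_j}(\omega^{j+1})\exp\Big(\frac V{L^2}\big[\eta(Y_{j+1}-Y_j)+\kappa(1-\theta_j)(X_{j+1}-X_j)\big]\Big).
\]
The sum over $j<N$ of the terms in square brackets is at least $\eta Y_N+\kappa\int_0^{\min\{X_N,X_*\}}(1-x/X_*)\,dx$. On success, this is at least $\eta Y_*$ or at least $\kappa X_*/2$, and both equal $\Pc(s-\eta)$. By \eqref{eq:Zj}, each successful sequence therefore obeys
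\begin{equation}\label{eq:weight}
\prod_{j=1}^Nm_s(\omega^j)\ge\mathbb Q(\omega^1,\dots,\omega^N)\,(ctL)^N\exp\big(\Pc(s-\eta)V/L^2\big).
\end{equation}

\medskip\noindent\emph{Joining the pieces.}
Only consecutive pieces can intersect. Follow $\omega^1$ to its first point $b_1$ on $\omega^2$. Then follow $\omega^2$ from $b_1$ to its first point $b_2$ on $\omega^3$, and so on, finishing at $x_N$. The result is a self-avoiding walk in $\Lambda$. To recover the pieces from it, we must specify the points $b_j$, for which there are at most $(2tL+1)^{N-1}$ choices. For each $j<N$ we must also specify $x_j$ and the two erased walks between $b_j$ and $x_j$, each of at most $2tL$ steps. By \eqref{eq:ptwise}, the total weight of the latter data is at most
\[
\sum_{y\in\Lambda}\big(C\Gamma(y-b_j)+C_tL/V\big)^2\le C+o(1),
\]
since $d>4$ and $L^2\ll V$. So the sum of $\prod_jm_s(\omega^j)$, over all $x_0$ and all sequences with $N$ pieces, is at most $(CtL)^{N-1}Z(s)$.

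We divide \eqref{eq:weight} by $(CtL)^{N-1}$, and sum over successful sequences and over $x_0$. Assuming, as we may, that $c\le C$, we get
\[
N_*Z(s)\gtrsim VL\,(c/C)^{N_*}\exp\big(\Pc(s-\eta)V/L^2\big).
\]
Since $N_*L^2/V\to Y_*/t$, letting $R\to\infty$ and then $t\to\infty$ completes the proof.
\end{proof}

\end{document}
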